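\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{construction}[subsubsection]{Construction}
\newtheorem{example}[subsubsection]{Example}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\Pre}{\mathbf{Pre}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Nis}{\mathrm{Nis}}
\newcommand{\et}{\textup{\'et}}
\newcommand{\prp}{\mathrm{prop}}
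\newcommand{\fin}{\mathrm{fin}}
\newcommand{\adm}{\mathrm{adm}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\scrE}{\mathscr{E}}
\newcommand{\scrF}{\mathscr{F}}
\newcommand{\scrG}{\mathscr{G}}
\newcommand{\ol}{\overline}
\newcommand{\ul}{\underline}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{Cohomological correspondences and the exceptional direct image}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F42, 14F20, 19E15}
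\keywords{Correspondences, six operations, Suslin homology, cohomology with compact supports}

\begin{abstract}
We prove that the functor $f_!$ of stable motivic homotopy theory is the motivic localization of the naive functor of sections with proper support, and also of sections with finite support. This holds for every separated morphism of finite type over a noetherian base of finite dimension, and for all coefficients. We also prove that, over an algebraically closed field, the \'etale cohomology with compact supports of any complex of $\Z/N$-sheaves, with $N$ invertible, is the Suslin complex of its cohomology with finite supports.
\end{abstract}

\maketitle

\section{Introduction}

The cohomology with compact supports of a locally compact space is the colimit of the cohomology groups supported on its compact subsets. It has been known since the beginnings of \'etale cohomology that this definition does not work for algebraic varieties. If $X$ is a smooth affine curve over an algebraically closed field, its complete subvarieties are finite, and the colimit in question is
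\[
\colim_Z\RG_Z(X,\Z/N)\simeq\bigoplus_{x\in X\text{ closed}}\Z/N(-1)[-2].
\]
This is infinite in degree two and zero in degree one. The functor $f_!$ is therefore defined by means of a compactification, both in \'etale cohomology \cite[XVII]{SGA4} and in motivic homotopy theory \cite{Ayoub,CD}.

The naive colimit has nevertheless returned in the theory of motives, now with a smooth scheme of parameters. Given smooth schemes $U$ and $X$ and a suitably twisted cohomology theory $A^*$, one considers the classes on $X\times U$ whose support is finite over $U$. In this way one obtains
\begin{itemize}
\item Voevodsky's finite correspondences, from Chow groups;
\item the Milnor--Witt correspondences of Calm\`es and Fasel \cite{CF}, from Chow--Witt groups;
\item the finite $A$-correspondences of Druzhinin and Kolderup \cite{DK}, from any good cohomology theory; and
\item the spaces of finite $E$-correspondences of Elmanto, Hoyois, Khan, Sosnilo and Yakerson \cite{EHKSY2}, from any motivic ring spectrum $E$.
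\end{itemize}
Druzhinin and Kolderup showed that strict homotopy invariance and cancellation hold for all their categories of correspondences. This leads to the question of what the construction computes.

The purpose of this paper is to show that it computes $f_!$. No ring structure, orientation or smoothness is needed for this, and the coefficients need not come from the base. Let $f\colon X\to S$ be separated of finite type, and let $F\in\SH(X)$. Consider the presheaves
\begin{equation}\label{eq:naive}
U\longmapsto\colim_{Z\subseteq X\times_SU}\Gamma_Z(X\times_SU,\,F\wedge\G_m^{\wedge n}),\qquad n\ge0,
\end{equation}
on smooth $S$-schemes, where $Z$ runs through the closed subsets that are proper over $U$. Our main result, Theorem~\ref{thm:main}, says that \emph{the motivic spectrum generated by these presheaves is $f_!F$, and that the same is true if $Z$ is required to be finite over $U$}. For proper $f$ the second assertion is a moving lemma, valid for singular $X$ and arbitrary $F$. The proof uses neither resolution of singularities nor alterations, and no prime is inverted.

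Over a field the localization can be made explicit, and no sheafification remains. For motivic spectra this is Theorem~\ref{thm:field}. The answer is simplest in \'etale cohomology. If $X$ is separated of finite type over an algebraically closed field in which $N$ is invertible, then by Theorem~\ref{thm:etale}
\begin{equation}\label{eq:etale-intro}
\RG_c(X,F)\simeq\Bigl|\colim_{Z\subseteq X\times\Delta^\bullet}\RG_Z(X\times\Delta^\bullet,F)\Bigr|
\qquad\text{for all }F\in\D(X_\et,\Z/N),
\end{equation}
with $Z$ proper, or finite, over the algebraic simplex. The naive definition is thus the term of degree zero of a simplicial object whose realization is the correct one. Two consequences are an extension of Suslin and Voevodsky's theorem on singular homology to constructible coefficients (Corollary~\ref{cor:SV}), and a tubular neighborhood theorem that uses only Zariski neighborhoods (Corollary~\ref{cor:tube}).

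\subsection{Outline}
Section~\ref{sec:coeff} lists the properties of the six operations that we use. In Section~\ref{sec:supports} we define the naive direct image $f_\Phi$ attached to a family of supports $\Phi$, together with its comparison map to $f_!$.

Cohomology with supports does not commute with arbitrary base change, and this is the main difficulty in the proof. Section~\ref{sec:cartesian} introduces the presheaves that do commute with base change. In Section~\ref{sec:smooth} we treat smooth $f$. Classes supported on graphs of morphisms give a section of the comparison map. To see that they account for everything, we write $f_\Phi F$ as a colimit of direct images of coefficients that are themselves properly supported. Section~\ref{sec:general} removes the smoothness assumption and applies the result to correspondences.

The explicit formulas are proved in Sections~\ref{sec:field} and~\ref{sec:etale}. Only these two sections use transfers.

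\subsection{Relationship to other works}
For smooth $X$ and constant coefficients, the comparison map from finite $E$-correspondences to $E$-homology is constructed in \cite[\S4]{EHKSY2}. The closest earlier comparison theorems concern particular kinds of cycles. Suslin and Voevodsky \cite{SV} computed \'etale homology with constant coefficients by finite relative cycles. Friedlander and Voevodsky \cite{FV} proved a duality theorem for equidimensional cycles, assuming resolution of singularities. Garkusha and Panin \cite{GP-motives} computed suspension spectra of smooth schemes over infinite perfect fields by framed correspondences; see also \cite{EHKSY1}.

A related line of work compares categories of motives with categories of modules. This was done by R\"ondigs and {\O}stv{\ae}r \cite{RO} in characteristic zero, and in \cite{HKO,EK} after inverting the characteristic. A recent preprint of Zhang \cite{Zhang} treats Voevodsky's motives over more general bases. We do not use these results. Tubular neighborhoods built from \'etale neighborhoods of $D\times\Delta^\bullet$ are due to Levine \cite{Levine}. The idea of recovering a finitely supported class from classes carried by single moving points goes back to Segal's work on configuration spaces \cite{Segal}.

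\subsection{Conventions and notation}
All base schemes are noetherian of finite Krull dimension. We write $\Sm_S$ for the category of smooth separated $S$-schemes of finite type, and $X_U$ for $X\times_SU$. The pullback to $X_U$ of a coefficient object $F$ on $X$ is denoted by $F_U$. Limits and colimits are taken in the $\infty$-categorical sense.

If $P$ is a presheaf with values in a stable $\infty$-category and $Z\subseteq Y$ is closed, we put
\[
\Gamma_Z(Y,P)=\fib\bigl(P(Y)\to P(Y\setminus Z)\bigr).
\]
We also put $\Omega_\G P(U)=\fib(P(U\times\G_m)\to P(U\times1))$ and $\Sing P(U)=|P(U\times\Delta^\bullet)|$. Here $\Delta^\bullet$ is the standard cosimplicial scheme, and the bars denote geometric realization. For complexes, this is the total complex formed with direct sums.

\section{Coefficient categories}\label{sec:coeff}

We work in two settings at once. In each of them we have, for every base scheme $S$, an $\infty$-category $\Pre(S)$ of presheaves and a full subcategory $\T(S)\subseteq\Pre(S)$.

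\subsubsection{The motivic setting}
An object of $\Pre(S)$ is a sequence $(P_n)_{n\ge0}$ of presheaves of spectra on $\Sm_S$ with bonding maps $P_n\to\Omega_\G P_{n+1}$. The subcategory $\T(S)=\SH(S)$ consists of the objects for which every $P_n$ is an $\A^1$-invariant Nisnevich sheaf and every bonding map is an equivalence. For $F\in\SH(S)$, the presheaf $F_n$ is the cohomology theory represented by $F\wedge\G_m^{\wedge n}$.

Limits and colimits in $\Pre(S)$ are computed levelwise and sectionwise. All the constructions on presheaves below are also made levelwise. Their bonding maps are obtained by multiplying the test scheme, and any support over it, by $\G_m$. We therefore omit the index $n$ until Section~\ref{sec:general}.

\subsubsection{The \'etale setting}
We fix an algebraically closed field $k$ and put $\Lambda=\Z/N$ with $N$ invertible in $k$. Base schemes are of finite type over $k$. The objects of $\Pre(S)$ are the presheaves on $\Sm_S$ with values in $\D(\Lambda)$. The category $\T(S)=\D(S_\et,\Lambda)$ is embedded in $\Pre(S)$ by $F\mapsto(U\mapsto\RG(U_\et,F_U))$.

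\subsubsection{}
In both settings the following facts hold. See \cite{Ayoub} and \cite[\S2.4]{CD} for the motivic setting, and \cite[XII, XVI--XVIII]{SGA4} and \cite{CD-etale} for the \'etale setting.
\begin{itemize}
\item[(T1)] The inclusion $\T(S)\subseteq\Pre(S)$ has a left adjoint $L$, which inverts the maps that are equivalences on Nisnevich stalks. The functors $f_*$, and the functors $p^*$ for smooth $p$, are computed on presheaves. They have left adjoints $f^*$ and $p_\sharp$.
\item[(T2)] Let $i\colon Z\to Y$ be a closed immersion with open complement $u$. Then $i_*$ is fully faithful with image the kernel of $u^*$, and $i_*i^!F\to F\to u_*u^*F$ is a fiber sequence. We say that the objects in the image of $i_*$ are \emph{supported on $Z$}.
\item[(T3)] If $f=\ol f\circ j$ with $j$ an open immersion and $\ol f$ proper, then $f_!=\ol f_*j_\sharp$. This functor is compatible with composition and with arbitrary base change. If $p$ is smooth and $f'$, $p'$ are the base changes of $f$, $p$ along each other, then the mate $p_\sharp f'_!\to f_!p'_\sharp$ of $f'_!p'^*\simeq p^*f_!$ is an equivalence.
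\item[(T4)] If $s$ is a section of a smooth separated morphism $q$, then $q_\sharp s_*$ is an equivalence with inverse $s^!q^*$. These two functors commute with arbitrary base change.
\end{itemize}
A map in $\Pre(S)$ is an \emph{$L$-equivalence} if it is inverted by $L$. These maps are stable under colimits.

\section{Direct images with supports}\label{sec:supports}

In this section $f\colon X\to S$ is separated and of finite type.

\begin{definition}
A \emph{family of supports} $\Phi$ for $f$ assigns to each $U\in\Sm_S$ a set $\Phi(U)$ of closed subsets of $X_U$ that are proper over $U$. We require these sets to be stable under finite unions, and under inverse image along all morphisms of $\Sm_S$. We say that $\Phi$ \emph{contains graphs} if the graph of every $S$-morphism $U\to X$ belongs to $\Phi(U)$.

For $F\in\T(X)$, the \emph{naive direct image} $f_\Phi F\in\Pre(S)$ is given by
\[
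f_\Phi F(U)=\colim_{Z\in\Phi(U)}\Gamma_Z(X_U,F).
\]
The colimit is filtered, and the functor $f_\Phi$ is exact.
\end{definition}

\begin{example}
We write $\prp$ for the family of all closed subsets that are proper over $U$, and $\fin$ for those that are finite over $U$. We write $\adm$ for those that are finite and universally open over $U$. Over a field, the latter are the admissible subsets of \cite{CF,DK}. All three families contain graphs.
\end{example}

\begin{construction}\label{constr:eps}
Choose a compactification $f=\ol f\circ j$ with $j\colon X\to\ol X$. Every $Z\in\Phi(U)$ is closed in $\ol X_U$. Zariski excision and extension of support give
\[
\Gamma_Z(X_U,F)\xleftarrow{\ \simeq\ }\Gamma_Z(\ol X_U,j_\sharp F)\longrightarrow(j_\sharp F)(\ol X_U)=(f_!F)(U).
\]
Passing to the colimit, we obtain the \emph{comparison map}
\[
\varepsilon\colon f_\Phi F\to f_!F.
\]
On the term indexed by $i\colon Z\to X_U$, it is obtained by applying $(f_U)_!$ to the counit $i_*i^!F_U\to F_U$ and taking sections over $U$.

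Any two compactifications are dominated by the closure of $X$ in their product. It follows from (T3) that $\varepsilon$ does not depend on the choice.
\end{construction}

\begin{lemma}\label{lem:push}
Let $g\colon Y\to X$ be proper and let $G\in\T(Y)$. Then $f_\prp(g_*G)\simeq(fg)_\prp G$, compatibly with the comparison maps. If $g$ is a closed immersion, the same holds for finite supports.
\end{lemma}

\begin{proof}
We have $\Gamma_Z(X_U,g_*G)=\Gamma_{g^{-1}Z}(Y_U,G)$. The supports $g^{-1}Z$ are cofinal among the supports $W$ for $fg$, since $W\subseteq g^{-1}g(W)$. For the compatibility, choose a compactification $\ol g\colon\ol Y\to\ol X$ of $jg$ in which $Y$ is dense. Then $\ol g^{-1}(X)=Y$, and $j_\sharp g_*G$ is the direct image under $\ol g$ of the extension by zero of $G$.
\end{proof}

\begin{lemma}\label{lem:MV}
Let $X=X_1\cup X_2$ be an open cover, put $X_{12}=X_1\cap X_2$, and let $f_1,f_2,f_{12}$ be the restrictions of $f$. For every $F\in\T(X)$, the sequence
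\[
(f_{12})_\fin(F|_{X_{12}})\to(f_1)_\fin(F|_{X_1})\oplus(f_2)_\fin(F|_{X_2})\to f_\fin F
\]
is a cofiber sequence on Nisnevich stalks.
\end{lemma}

\begin{proof}
Consider the stalk at a point $u$ of $U\in\Sm_S$. A finite scheme over the henselization of $U$ at $u$ is a disjoint union of local schemes, and this decomposition is defined over some \'etale neighborhood. Hence the stalk of $f_\fin F$ is a direct sum $\bigoplus_zC_z$, indexed by the closed points $z$ of the fiber $X_u$. Here $C_z$ is the colimit over the supports whose closed fiber is contained in $\{z\}$. Over the henselization, such a support lies in every open subscheme that contains $z$. By Zariski excision, $C_z$ is unchanged if we replace $X$ by an open subscheme whose fiber contains $z$. The claim can now be checked on each summand.
\end{proof}

\section{Cartesian presheaves}\label{sec:cartesian}

Let $W\in\Sm_S$. We define $\Pre_{/W}$ in the same way as $\Pre(S)$, using the category $(\Sm_S)_{/W}$ instead of $\Sm_S$. Its test objects are thus pairs $(V,g)$, where $V\in\Sm_S$ and $g\colon V\to W$ is an \emph{arbitrary} $S$-morphism. For $H\in\Pre_{/W}$ and such a pair, let $H_g\in\Pre(V)$ be the restriction of $H$ to $\Sm_V$. We call $H_{\id}\in\Pre(W)$ the \emph{small part} of $H$.

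\begin{definition}
An object $H\in\Pre_{/W}$ is \emph{local} if $H_g\in\T(V)$ for all $(V,g)$. It is \emph{cartesian} if, in addition, the maps $g^*H_\id\to H_g$ given by pullback of sections are equivalences.
\end{definition}

Both conditions are preserved by restriction along any morphism $W'\to W$ of $\Sm_S$. The next lemma is the usual passage from a small site to a big one.

\begin{lemma}\label{lem:big}
Every $G\in\T(W)$ is the small part of a cartesian object $\ul G\in\Pre_{/W}$, and for every local $H$ the map $\Map(\ul G,H)\to\Map(G,H_\id)$ is an equivalence.
\end{lemma}

\begin{proof}
In the motivic setting, let $G'$ be the left Kan extension of $G$ along $\Sm_W\to(\Sm_S)_{/W}$, and let $\ul G$ be the reflection of $G'$ into the local objects. The universal property is then clear. The reflection is obtained by iterating Nisnevich sheafification, $\Sing$, $\Omega_\G$ and filtered colimits. Each of these commutes with $H\mapsto H_g$, so that $\ul G_g\simeq L(G'_g)$. Moreover, $G'_g$ is the inverse image of $G$ along $g$ in the sense of presheaves. Indeed, both constructions preserve colimits, and both send the presheaf represented by $W'\in\Sm_W$ to the one represented by $W'\times_WV$. Hence $\ul G_g\simeq g^*G$.

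In the \'etale setting, let $\ul G$ be the inverse image of $G$ from the small \'etale site of $W$ to the \'etale site on $(\Sm_S)_{/W}$. It satisfies $\ul G(V,g)=\RG(V_\et,g^*G)$. A local object is an \'etale hypersheaf, so the universal property holds by adjunction.
\end{proof}

From now on we identify $\T(W)$ with the category of cartesian objects of $\Pre_{/W}$. Restriction then corresponds to inverse image.

\subsubsection{}\label{par:sigma}
The restriction functor $\Pre(S)\to\Pre_{/W}$ has a left adjoint $\Sigma_W$, given by
\begin{equation}\label{eq:sigma}
\Sigma_WH(V)=\bigoplus_{g\colon V\to W}H(V,g).
\end{equation}
Let $\calP\to\Sm_S$ be the cartesian fibration with fibers $\Pre_{/W}$. A morphism $(W,H)\to(W',H')$ of $\calP$ consists of a morphism $W\to W'$ and a map from $H$ to the restriction of $H'$. The assignment $(W,H)\mapsto\Sigma_WH$ is a functor $\calP\to\Pre(S)$, namely the left adjoint to the inclusion of the fiber over $S$.

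\begin{corollary}\label{cor:sharp}
Let $w\colon W\to S$ be the structure map. If $G\in\Pre_{/W}$ is cartesian, then $L\Sigma_WG\simeq w_\sharp G$.
\end{corollary}

\begin{proof}
For $E\in\T(S)$, the restriction of $E$ to $\Pre_{/W}$ is local with small part $w^*E$. Lemma~\ref{lem:big} gives $\Map(\Sigma_WG,E)\simeq\Map_{\T(W)}(G,w^*E)$.
\end{proof}

\section{The comparison for smooth morphisms}\label{sec:smooth}

This section contains the main step of the paper:

\begin{theorem}\label{thm:smooth}
Let $f\colon X\to S$ belong to $\Sm_S$, and let $\Phi$ be a family of supports that contains graphs. Then $\varepsilon\colon f_\Phi F\to f_!F$ is an $L$-equivalence for every $F\in\T(X)$.
\end{theorem}

\subsection{Classes supported on graphs}
Let $\calA\to\Sm_S$ be the cartesian fibration whose fiber over $U$ is $\T(X_U)\subseteq\Pre_{/X_U}$. Thus a morphism $(U,A)\to(U',A')$ of $\calA$ is a morphism $g\colon U\to U'$ together with a map $A\to g^*A'$. We write $g$ also for $\id_X\times g$.

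\begin{construction}\label{constr:tau}
Let $(U,A)\in\calA$. Define $f_\Phi A\in\Pre_{/U}$ and $\delta A\in\Pre_{/X_U}$ by
\[
f_\Phi A(V,g)=\colim_{Z\in\Phi(V)}\Gamma_Z(X_V,g^*A),\qquad
\delta A\bigl(V,(x,g)\bigr)=\Gamma_{\mathrm{graph}(x)}(X_V,g^*A).
\]
Here $g\colon V\to U$ and $x\colon V\to X$ are $S$-morphisms. For $U=S$ the first formula is our previous definition. Both constructions commute with restriction along all morphisms $U'\to U$. Since $\Phi$ contains graphs, there is a natural morphism $(X_U,\delta A)\to(U,f_\Phi A)$ in $\calP$.

The object $\delta A$ is local, since its restriction to $\Sm_V$ is $\gamma^!g^*A$, where $\gamma\colon V\to X_V$ is the graph of $x$. It is usually not cartesian. Its small part is $\Delta^!\pr_1^*A$, where $\Delta$ is the diagonal of $X_U\times_UX_U$. Put
\[
\tau A=\Delta^!\pr_1^*A\in\T(X_U).
\]
By Lemma~\ref{lem:big} there is a map $\tau A\to\delta A$. Up to a contractible choice, it is the only map from a cartesian object to $\delta A$ that is an equivalence on small parts. This characterization is preserved by restriction along any $g\colon U'\to U$. Indeed, the small part of the restricted map is the base change map
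\[
g^*\Delta^!\pr_1^*A\to\Delta^!\pr_1^*g^*A,
\]
which is an equivalence by (T4). Consequently $(U,A)\mapsto(X_U,\tau A)$ is a functor $\calA\to\calP$, and the map $\tau A\to\delta A$ is natural on $\calA$.

By \ref{par:sigma} we obtain two functors $\calA\to\Pre(S)$ and a natural transformation between them:
\[
\theta\colon D_\gr(U,A)=\Sigma_{X_U}\tau A\longrightarrow D_\Phi(U,A)=\Sigma_Uf_\Phi A.
\]
Note that $D_\Phi(S,F)=f_\Phi F$.
\end{construction}

\begin{lemma}\label{lem:diag}
Let $(U,A)\in\calA$. The composite of the small part of $\tau A\to(f_\Phi A)|_{X_U}$ with the comparison map is a morphism $\tau A\to f_U^*(f_U)_!A$ whose adjoint
\[
(f_U)_\sharp\,\tau A\to(f_U)_!A
\]
is an equivalence.
\end{lemma}

\begin{proof}
To simplify the notation we write $f$ for $f_U$. By (T3) we have $f^*f_!A\simeq\pr_{2!}\pr_1^*A$. By the description of $\varepsilon$ in Construction~\ref{constr:eps}, the morphism in question is $\pr_{2!}$ applied to the counit $\Delta_*\Delta^!\pr_1^*A\to\pr_1^*A$. Its adjoint is therefore the composite
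\[
f_\sharp\pr_{2!}\Delta_*\Delta^!\pr_1^*A\longrightarrow f_!\pr_{1\sharp}\Delta_*\Delta^!\pr_1^*A\longrightarrow f_!A.
\]
The first map is the equivalence of (T3). The second is induced by the counit of the adjoint equivalence $(\pr_{1\sharp}\Delta_*,\Delta^!\pr_1^*)$ of (T4).
\end{proof}

\begin{lemma}\label{lem:retract}
For every $F\in\T(X)$, the composite $D_\gr(S,F)\xrightarrow{\theta}f_\Phi F\xrightarrow{\varepsilon}f_!F$ is an $L$-equivalence.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:sharp} we have $LD_\gr(S,F)\simeq f_\sharp\tau F$. The resulting map to $f_!F$ is that of Lemma~\ref{lem:diag}.
\end{proof}

\begin{lemma}\label{lem:supported}
Suppose that $A\in\T(X_U)$ is supported on some $Z\in\Phi(U)$. Then $f_\Phi A(V,g)=(g^*A)(X_V)$ for all $(V,g)$, and $\theta\colon D_\gr(U,A)\to D_\Phi(U,A)$ is an $L$-equivalence.
\end{lemma}

\begin{proof}
The object $g^*A$ is supported on $g^{-1}Z\in\Phi(V)$. Hence the colimit defining $f_\Phi A(V,g)$ is eventually constant with value $(g^*A)(X_V)$. In other words, $(f_\Phi A)_g=(f_V)_*g^*A$.

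Since $Z$ is proper over $U$, it follows from (T2) and (T3) that $f_\Phi A$ is cartesian, and that the comparison map identifies its small part with $(f_U)_!A$. Let $p\colon U\to S$ be the structure map. By Corollary~\ref{cor:sharp}, the map $L\theta$ is obtained by applying $p_\sharp$ to the equivalence of Lemma~\ref{lem:diag}.
\end{proof}

\subsection{Approximation by supported coefficients}
We now fix $F\in\T(X)$. For $Z\in\Phi(U)$ with inclusion $i$, put $F\langle Z\rangle=i_*i^!F_U$. Let $\calK$ be the full subcategory of $\calA_{/(S,F)}$ spanned by the objects
\[
\bigl(U,\ g^*F\langle Z'\rangle\to F_U\bigr),\qquad g\colon U\to U',\quad Z'\in\Phi(U').
\]
This category is essentially small, and $\calK\to\Sm_S$ is a cartesian fibration. Every object of $\calK$ satisfies the hypothesis of Lemma~\ref{lem:supported}. We must allow all the inverse images $g^*F\langle Z'\rangle$, because the map $g^*F\langle Z'\rangle\to F\langle g^{-1}Z'\rangle$ need not be an equivalence.

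\begin{lemma}\label{lem:colim}
The canonical map $\colim_\calK D_\Phi\to D_\Phi(S,F)=f_\Phi F$ is an equivalence in $\Pre(S)$.
\end{lemma}

\begin{proof}
We evaluate at $V\in\Sm_S$. Let $\calK_{V/}=\calK\times_{\Sm_S}(\Sm_S)_{V/}$ be the category of objects $(U,A\to F_U)$ of $\calK$ equipped with a morphism $g\colon V\to U$. The projection $\calK_{V/}\to\calK$ is a left fibration whose fibers are the sets $\Hom_S(V,U)$. By \eqref{eq:sigma} and Lemma~\ref{lem:supported},
\[
\Bigl(\colim_\calK D_\Phi\Bigr)(V)\simeq\colim_{\calK_{V/}}\,(g^*A)(X_V).
\]
Let $\calK_V\subseteq\T(X_V)_{/F_V}$ be the fiber of $\calK$ over $V$. Since $\calK\to\Sm_S$ is a cartesian fibration, the inclusion $\calK_V\to\calK_{V/}$ has a right adjoint, given by $A\mapsto g^*A$. Our diagram factors through this right adjoint, and right adjoints are cofinal. The colimit is therefore
\[
\colim_{(A\to F_V)\in\calK_V}A(X_V).
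\]

Finally, the functor $\Phi(V)\to\calK_V$ given by $Z\mapsto F\langle Z\rangle$ is cofinal. By \cite[Theorem 4.1.3.1]{Lurie}, it is enough to show that
\[
\colim_{Z\in\Phi(V)}\Map_{/F_V}(A,F\langle Z\rangle)
\]
is contractible for each $A\in\calK_V$. This colimit is filtered, and by (T2) its terms are contractible as soon as $A$ is supported on $Z$. Since $F\langle Z\rangle(X_V)=\Gamma_Z(X_V,F)$, we arrive at $f_\Phi F(V)$. On the term indexed by $Z$, the canonical map is the structure map of this colimit, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Consider the maps
\[
\colim_\calK D_\gr\xrightarrow{\ \alpha\ }D_\gr(S,F)\xrightarrow{\ \theta\ }f_\Phi F\xrightarrow{\ \varepsilon\ }f_!F.
\]
By naturality of $\theta$, the map $\theta\alpha$ is also the composite
\[
\colim_\calK D_\gr\longrightarrow\colim_\calK D_\Phi\longrightarrow f_\Phi F.
\]
Hence it is an $L$-equivalence by Lemmas~\ref{lem:supported} and~\ref{lem:colim}. The map $\varepsilon\theta$ is an $L$-equivalence by Lemma~\ref{lem:retract}. Thus $L\theta$ has both a right and a left inverse. It follows that $L\theta$ and $L\varepsilon$ are equivalences.
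\end{proof}

\section{The comparison theorem}\label{sec:general}

\begin{theorem}\label{thm:main}
Let $f\colon X\to S$ be a separated morphism of finite type, and let $F\in\T(X)$. Then the natural maps
\[
L(f_\fin F)\longrightarrow L(f_\prp F)\longrightarrow f_!F
\]
are equivalences.
\end{theorem}

\begin{proof}
We show that $\varepsilon$ is an $L$-equivalence for both families. Call $X$ \emph{embeddable} if it admits a closed immersion into an object of $\Sm_S$. In this case the claim follows from Lemma~\ref{lem:push} and Theorem~\ref{thm:smooth}. Open subschemes of embeddable schemes are embeddable, and every $X$ has a finite open cover by embeddable schemes.

For finite supports, we use induction on the size of such a cover. Write $X=X_1\cup X_2$, where $X_1$ is embeddable and $X_2$ has a smaller cover. Then $X_{12}$ is embeddable. Using one compactification for all four schemes, we see that $\varepsilon$ maps the sequence of Lemma~\ref{lem:MV} to the Mayer--Vietoris cofiber sequence for $f_!F$. The claim for $X$ follows from (T1).

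For proper supports, we use noetherian induction on $X$. By Chow's lemma there is a proper morphism $g\colon Y\to X$ that is an isomorphism over a dense open subscheme, with $Y$ embeddable. The claim holds for $g_*g^*F$ by Lemma~\ref{lem:push}. By (T2), the fiber of $F\to g_*g^*F$ has the form $i_*F_0$ for a nowhere dense closed subscheme $i\colon X_0\to X$. The claim holds for $i_*F_0$ by Lemma~\ref{lem:push} and the induction hypothesis. Hence it holds for $F$.
\end{proof}

\subsection{Cohomological correspondences}
We specialize to the motivic setting. For $E\in\SH(S)$, define the \emph{spectrum of $E$-correspondences} from $U\in\Sm_S$ to $X$ with supports in $\Phi$ as
\[
\mathbf{Cor}^E_\Phi(U,X)=(f_\Phi f^!E)_0(U).
\]
For $\Phi=\fin$, this is the colimit of the Borel--Moore $E$-homology spectra of the finite subschemes $Z\subseteq X_U$ relative to $U$. Its infinite loop space is the space of finite $E$-correspondences of \cite{EHKSY2}. If $S=\Spec k$, $X$ is smooth and $E$ is an $\mathrm{MSL}$-algebra, then the Thom isomorphism identifies $\pi_0\mathbf{Cor}^E_\adm(U,X)$ with the group $\Cor^E_k(U,X)$ of \cite{DK}.

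\begin{corollary}\label{cor:corr}
For every $E\in\SH(S)$, the presheaves $\mathbf{Cor}_\fin^{E\wedge\G_m^{\wedge n}}(-,X)$, $n\ge0$, generate the motivic spectrum $f_!f^!E$. If $X$ is smooth over $S$, this spectrum is $E\wedge\Sigma^\infty X_+$, and one may also use admissible supports.
\end{corollary}

\begin{proof}
Apply Theorems~\ref{thm:main} and~\ref{thm:smooth} to $F=f^!E$. For smooth $f$ we have $f_!f^!\simeq f_\sharp f^*$.
\end{proof}

\begin{remark}
For general $F$, the stabilization with respect to $\G_m$ cannot be omitted. Let $X=\G_m$ over a field $k$, and let $F$ be the motivic cohomology spectrum. Motivic cohomology of weight zero vanishes when the support is nowhere dense in a smooth scheme, so $(f_\prp F)_0=0$. On the other hand, $(f_!F)_0(k)$ is the fiber of the diagonal map $\Z\to\Z^2$, which is not zero. We do not determine here for which $F$ the term of level zero already suffices.
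\end{remark}

\section{An explicit formula over a field}\label{sec:field}

In this section we work in the motivic setting, and $S=\Spec k$ for an infinite perfect field $k$.

\begin{theorem}\label{thm:field}
Let $f\colon X\to\Spec k$ be separated of finite type, let $F\in\SH(X)$, and let $\Phi$ be $\fin$ or $\prp$. Then the comparison map induces an equivalence
\[
\colim_n\,\bigl|\Omega_\G^n(f_\Phi F)_n(U\times\Delta^\bullet)\bigr|\xrightarrow{\ \simeq\ }(f_!F)_0(U)
\]
whenever $U$ is the henselization of a smooth $k$-scheme at a point. For $U=\Spec k$, the right hand side is the cohomology of $X$ with compact supports and coefficients in $F$.
\end{theorem}

\subsubsection{}
By a \emph{framed presheaf} we mean a quasi-stable linear framed presheaf of abelian groups in the sense of \cite{GP-presheaves}. We use the following results of Garkusha and Panin \cite{GP-presheaves}, completed in characteristic two by \cite{DP}. Let $\scrF$ be a homotopy invariant framed presheaf.
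\begin{itemize}
\item[(F1)] The presheaves $\mathrm H^i_\Nis(-,\scrF_\Nis)$ are homotopy invariant framed presheaves, and $\scrF\to\scrF_\Nis$ preserves the transfers.
\item[(F2)] If $\scrF$ vanishes on all finitely generated field extensions of $k$, then $\scrF_\Nis=0$.
\item[(F3)] If $K$ is such an extension and $W\subseteq\A^1_K$ is open, then $\scrF(W)\simeq\RG_\Nis(W,\scrF_\Nis)$.
\end{itemize}

\begin{lemma}\label{lem:framed}
The homotopy presheaves of $(f_\Phi F)_n$ are framed presheaves.
\end{lemma}

\begin{proof}
Write $h(U,Z)=X_U/(X_U\setminus Z)$, a pointed Nisnevich sheaf on $\Sm_X$. Then
\[
\pi_q(f_\Phi F)_n(U)=\colim_{Z\in\Phi(U)}\bigl[\Sigma^q\Sigma^\infty h(U,Z),\,F\wedge\G_m^{\wedge n}\bigr]_{\SH(X)}.
\]
Let $c$ be a framed correspondence of level $m$ from $U$ to $U'$, with support $C$, and let $Z'\in\Phi(U')$. Pull $Z'$ back to $X_C$, and let $Z$ be the image of the result in $X_U$. Since $C$ is finite over $U$, we have $Z\in\Phi(U)$. The base change of $c$ to $X$ restricts to a framed correspondence from $X_U\setminus Z$ to $X_{U'}\setminus Z'$. By Voevodsky's lemma \cite[Appendix A]{EHKSY1}, it therefore induces a map of sheaves
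\[
h(U,Z)\wedge(\PP^1,\infty)^{\wedge m}\to h(U',Z')\wedge(\A^1/\G_m)^{\wedge m}.
\]
This gives a map $\Sigma^\infty h(U,Z)\to\Sigma^\infty h(U',Z')$, compatible with enlargement of the supports, and hence an action of $c$.

The maps of sheaves above are quotients of the usual maps for $X_U$ and $X_{U'}$. Hence they respect composition, and the suspension correspondence acts as the identity. If $C=C_1\amalg C_2$, the map factors through the wedge of the two collapse maps for $C_1$ and $C_2$. It is then stably the sum of the two corresponding maps, which proves linearity.
\end{proof}

\begin{lemma}\label{lem:good}
Let $P$ be a presheaf of spectra on $\Sm_k$ whose homotopy presheaves are framed presheaves, and let $MP$ be the Nisnevich sheafification of $\Sing P$. Then $MP$ is $\A^1$-invariant, and $M\Omega_\G P\to\Omega_\G MP$ is an equivalence.
\end{lemma}

\begin{proof}
Suppose first that $P$ is a homotopy invariant framed presheaf $\scrF$ placed in degree zero. The first claim is (F1). Consider the kernel and the cokernel of $\scrF(-\times\G_m)\to\scrF_\Nis(-\times\G_m)$, and the presheaves $\mathrm H^i_\Nis(-\times\G_m,\scrF_\Nis)$ for $i>0$. They are homotopy invariant framed presheaves by (F1), and they vanish on fields by (F3). Their sheafifications vanish by (F2), which gives the second claim.

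The class of presheaves satisfying both claims is stable under shifts, extensions and filtered colimits. It contains $P$ if it contains every truncation $\tau_{\le m}P$. Indeed, $\Sing$ preserves connectivity, and sheafification lowers the connectivity of the sections over $U$ by at most $\dim U$. It therefore contains every presheaf whose homotopy presheaves belong to it.

If $\scrF$ is any framed presheaf, the homotopy presheaves of $\Sing\scrF$ are homotopy invariant framed presheaves. So the class contains $\Sing\scrF$, hence $\scrF$, and hence every $P$ as in the statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:field}]
Put $P=f_\Phi F$. The map $P\to(MP_n)_n$ is an $L$-equivalence. By Lemmas~\ref{lem:framed} and~\ref{lem:good}, each $MP_n$ is an $\A^1$-invariant Nisnevich sheaf. The homotopy presheaves of $\Omega_\G^rP_n$ are again framed presheaves, so repeated use of Lemma~\ref{lem:good} gives
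\[
(LP)_0\simeq\colim_n\Omega_\G^nMP_n\simeq\colim_nM\Omega_\G^nP_n.
\]
The left hand side is $(f_!F)_0$ by Theorem~\ref{thm:main}. Sheafification does not change the value at $U$, and the theorem follows.
\end{proof}

\section{\'Etale cohomology with compact supports}\label{sec:etale}

In this section we work in the \'etale setting. Thus $k$ is algebraically closed, $\Lambda=\Z/N$ with $N$ invertible in $k$, and $f\colon X\to\Spec k$ is separated of finite type.

\begin{theorem}\label{thm:etale}
For every $F\in\D(X_\et,\Lambda)$, and for $\Phi$ equal to $\fin$ or $\prp$, the comparison map induces an equivalence
\[
\Bigl|\colim_{Z\in\Phi(\Delta^\bullet)}\RG_Z(X\times\Delta^\bullet,F)\Bigr|\xrightarrow{\ \simeq\ }\RG_c(X,F).
\]
\end{theorem}

\subsubsection{}
By Theorem~\ref{thm:main} we have $L(f_\Phi F)\simeq\RG_c(X,F)$ in $\T(k)=\D(\Lambda)$. Theorem~\ref{thm:etale} is therefore a consequence of the next two lemmas.

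\begin{lemma}\label{lem:tr}
The cohomology presheaves of $f_\Phi F$ are presheaves with transfers.
\end{lemma}

\begin{proof}
By \cite[Theorem 4.5.2]{CD-etale}, the category $\D(X_\et,\Lambda)$ is equivalent to the category of \'etale motives with transfers over $X$. Under this equivalence, $\RG_Z(X_U,F)$ is the complex of maps to $F$ from the sheaf $\Lambda_{\mathrm{tr}}(X_U)/\Lambda_{\mathrm{tr}}(X_U\setminus Z)$.

Let $c$ be a finite correspondence from $U$ to $U'$, and let $Z'\in\Phi(U')$. Define $Z\in\Phi(U)$ from the support of $c$ as in the proof of Lemma~\ref{lem:framed}. The base change of $c$ to $X$ carries $X_U\setminus Z$ into $X_{U'}\setminus Z'$, so it induces a map of the quotient sheaves. After enlarging the supports, these maps are additive in $c$ and compatible with composition.
\end{proof}

\begin{lemma}\label{lem:rigid}
If the cohomology presheaves of $P\in\Pre(k)$ admit transfers, then the natural map $|P(\Delta^\bullet)|\to|(LP)(\Delta^\bullet)|\simeq LP$ is an equivalence.
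\end{lemma}

\begin{proof}
This is the argument of Suslin and Voevodsky \cite{SV}. Let $C$ be the constant presheaf with value $|P(\Delta^\bullet)|$. We claim that $C\to\Sing P$ induces isomorphisms on \'etale cohomology sheaves. The functor $\Sing$ preserves colimits and connectivity, so by truncation we may assume that $P$ is a single presheaf with transfers. The cohomology presheaves of $\Sing P$ are then homotopy invariant presheaves of $\Lambda$-modules with transfers. By Suslin's rigidity theorem \cite[Theorem 7.20]{MVW}, the \'etale sheafification of such a presheaf $\scrF$ is constant with value $\scrF(k)$. This proves the claim.

The objects of $\T(k)$ are $\A^1$-invariant \'etale hypersheaves. Hence both maps $C\to\Sing P\leftarrow P$ are $L$-equivalences. Finally, $LC\simeq|P(\Delta^\bullet)|$.
\end{proof}

\subsection{Zariski tubular neighborhoods}

\begin{corollary}\label{cor:tube}
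Suppose that $X$ is proper, and let $D\subseteq X$ be closed. For every $F\in\D(X_\et,\Lambda)$, restriction induces an equivalence
\[
\Bigl|\colim_{W\supseteq D\times\Delta^\bullet}\RG(W,F)\Bigr|\xrightarrow{\ \simeq\ }\RG(D,F),
\]
where $W$ runs through the Zariski open neighborhoods of $D\times\Delta^\bullet$ in $X\times\Delta^\bullet$.
\end{corollary}

\begin{proof}
The complements of these neighborhoods are exactly the proper supports for $X\setminus D$. By Theorem~\ref{thm:etale} and homotopy invariance, the left hand side is the cofiber of $\RG_c(X\setminus D,F)\to\RG(X,F)$.
\end{proof}

\subsection{Singular homology with constructible coefficients}
Let $\scrG$ be a constructible sheaf of $\Lambda$-modules on $X$. For any separated $k$-scheme $U$ of finite type, put
\[
\scrE^q(U)=\colim_Z\Ext^q_U(\pi_*(\scrG|_Z),\Lambda),
\]
where $Z\subseteq X_U$ runs through the closed subsets for which $\pi\colon Z\to U$ is finite. Since $\pi_*$ commutes with base change, $\scrE^q$ is a presheaf. Define the complex of \emph{singular chains} by $\mathrm C_*(X,\scrG)=\scrE^0(\Delta^\bullet)$. On a normal connected scheme, the sheaf $\Lambda$ is the direct image of its restriction to the generic point. It follows that
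\[
\mathrm C_n(X,\scrG)\cong\bigoplus_Z\Hom\bigl(\scrG|_{\Spec k(Z)},\Lambda\bigr),
\]
where $Z$ runs through the subvarieties of $X\times\Delta^n$ that are finite and surjective over $\Delta^n$. For $\scrG=\Lambda$ these are Suslin's chains, and the following statement is the main theorem of \cite{SV}.

\begin{corollary}\label{cor:SV}
For every constructible sheaf $\scrG$ of $\Lambda$-modules on $X$, there are natural isomorphisms
\[
\mathrm H_i\bigl(\mathrm C_*(X,\scrG)\bigr)\cong\Hom\bigl(\mathrm H^i_\et(X,\scrG),\Lambda\bigr).
\]
\end{corollary}

\begin{proof}
Let $F$ be the Verdier dual of $\scrG$, so that $\RG_c(X,F)\simeq\RHom(\RG(X,\scrG),\Lambda)$. For smooth $U$, the pairing $\scrG\otimes F\to f^!\Lambda$ and the counit $f_!f^!\Lambda\to\Lambda$ give equivalences
\[
\RG_Z(X_U,F)\simeq\RHom_U(\pi_*(\scrG|_Z),\Lambda),
\]
compatible with pullback. Thus the cohomology presheaves of $f_\fin F$ are the restrictions of the $\scrE^q$ to $\Sm_k$. By Theorem~\ref{thm:etale}, it remains to show that $\scrE^q(\Delta^\bullet)$ is acyclic for $q>0$.

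The spectra of valuation rings with algebraically closed fraction field form a conservative family of points for the h-topology \cite{GK}. On such a spectrum, $\Lambda$ is the direct image of an injective sheaf on the generic point, so it is injective. For constructible sheaves, Ext groups commute with the passage to the limit. Hence the h-sheafification of $\scrE^q$ vanishes for $q>0$.

Let $C$ be the constant presheaf with value $|\scrE^q(\Delta^\bullet)|$. By Lemma~\ref{lem:tr} and the proof of Lemma~\ref{lem:rigid}, the map $C\to\Sing\scrE^q$ is an \'etale-local quasi-isomorphism on smooth schemes. Every $k$-scheme of finite type has an h-cover by a smooth one \cite{deJong}, so the map is an h-local quasi-isomorphism. The h-cohomology with coefficients in $\Lambda$ agrees with \'etale cohomology \cite[\S10]{SV}, and in particular it is homotopy invariant. Therefore
\[
\RHom\bigl(|\scrE^q(\Delta^\bullet)|,\Lambda\bigr)\simeq\RHom_{\mathrm h}(\Sing\scrE^q,\Lambda)\simeq\RHom_{\mathrm h}(\scrE^q,\Lambda)=0.
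\]
Since $\Lambda$ is an injective cogenerator of the category of $\Lambda$-modules, the complex $\scrE^q(\Delta^\bullet)$ is acyclic.
\end{proof}

\begin{thebibliography}{EHKSY21}

\bibitem[Ayo07]{Ayoub} J. Ayoub, \emph{Les six op\'erations de Grothendieck et le formalisme des cycles \'evanescents dans le monde motivique I, II}, Ast\'erisque 314, 315 (2007).

\bibitem[CF14]{CF} B. Calm\`es and J. Fasel, \emph{The category of finite MW-correspondences}, arXiv:1412.2989.

\bibitem[CD16]{CD-etale} D.-C. Cisinski and F. D\'eglise, \emph{\'Etale motives}, Compos. Math. 152 (2016).

\bibitem[CD19]{CD} D.-C. Cisinski and F. D\'eglise, \emph{Triangulated categories of mixed motives}, Springer, 2019.

\bibitem[dJ96]{deJong} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem[DK18]{DK} A. Druzhinin and H. Kolderup, \emph{Cohomological correspondence categories}, arXiv:1808.05803.

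\bibitem[DP18]{DP} A. Druzhinin and I. Panin, \emph{Surjectivity of the \'etale excision map for homotopy invariant framed presheaves}, arXiv:1808.07765.

\bibitem[EHKSY20]{EHKSY2} E. Elmanto, M. Hoyois, A. A. Khan, V. Sosnilo and M. Yakerson, \emph{Framed transfers and motivic fundamental classes}, J. Topol. 13 (2020), arXiv:1809.10666.

\bibitem[EHKSY21]{EHKSY1} E. Elmanto, M. Hoyois, A. A. Khan, V. Sosnilo and M. Yakerson, \emph{Motivic infinite loop spaces}, Camb. J. Math. 9 (2021).

\bibitem[EK17]{EK} E. Elmanto and H. Kolderup, \emph{On modules over motivic ring spectra}, arXiv:1708.05651.

\bibitem[FV00]{FV} E. M. Friedlander and V. Voevodsky, \emph{Bivariant cycle cohomology}, in: Cycles, transfers, and motivic homology theories, Ann. of Math. Stud. 143, 2000.

\bibitem[GK15]{GK} O. Gabber and S. Kelly, \emph{Points in algebraic geometry}, J. Pure Appl. Algebra 219 (2015).

\bibitem[GP20]{GP-presheaves} G. Garkusha and I. Panin, \emph{Homotopy invariant presheaves with framed transfers}, Camb. J. Math. 8 (2020).

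\bibitem[GP21]{GP-motives} G. Garkusha and I. Panin, \emph{Framed motives of algebraic varieties (after V. Voevodsky)}, J. Amer. Math. Soc. 34 (2021).

\bibitem[HK{\O}17]{HKO} M. Hoyois, S. Kelly and P. A. {\O}stv{\ae}r, \emph{The motivic Steenrod algebra in positive characteristic}, J. Eur. Math. Soc. 19 (2017).

\bibitem[Lev07]{Levine} M. Levine, \emph{Motivic tubular neighborhoods}, Doc. Math. 12 (2007).

\bibitem[Lur09]{Lurie} J. Lurie, \emph{Higher topos theory}, Ann. of Math. Stud. 170, 2009.

\bibitem[MVW06]{MVW} C. Mazza, V. Voevodsky and C. Weibel, \emph{Lecture notes on motivic cohomology}, Clay Math. Monogr. 2, 2006.

\bibitem[R{\O}08]{RO} O. R\"ondigs and P. A. {\O}stv{\ae}r, \emph{Modules over motivic cohomology}, Adv. Math. 219 (2008).

\bibitem[Seg73]{Segal} G. Segal, \emph{Configuration-spaces and iterated loop-spaces}, Invent. Math. 21 (1973).

\bibitem[SGA4]{SGA4} M. Artin, A. Grothendieck and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas, Tome 3}, Lecture Notes in Math. 305, 1973.

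\bibitem[SV96]{SV} A. Suslin and V. Voevodsky, \emph{Singular homology of abstract algebraic varieties}, Invent. Math. 123 (1996).

\bibitem[Zha26]{Zhang} B. Zhang, \emph{Voevodsky's motives and zeroth slice of motivic sphere}, arXiv:2610.34898.

\end{thebibliography}

\end{document}
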